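# The Maximum and the Freezing Transition of the Characteristic Polynomial of Two-Dimensional Coulomb Gases

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the extreme values of $p_n(z)=\prod_{j=1}^n(z-z_j)$, where the $z_j$ are the eigenvalues of a random normal matrix with a general regular potential. The complex Ginibre ensemble is a special case. We prove that the maximum of the centered field $\log|p_n|$ over a bulk region, minus $\frac1{\sqrt2}(\log n-\frac34\log\log n)$, converges in law to a Gumbel variable shifted by the logarithm of a critical Gaussian multiplicative chaos. This is the planar form of the Fyodorov–Hiary–Keating conjecture. We also find the limit of the measures $|p_n|^\gamma$ for all $\gamma\ge2\sqrt2$, that is, at the critical point and throughout the frozen phase. The proof uses the Ward identity to replace the field by an independent Gaussian field, one scale at a time.

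## 1 Introduction and statement of results

Put $dA=d^2z/\pi$ and $\Delta=\partial\bar\partial$. To a potential $Q\colon\mathbb C\to\mathbb R$ and a weight $\omega$ one attaches the partition function
$$Z_n[Q,\omega]:=\int_{\mathbb C^n}\prod_{j<k}|z_j-z_k|^2\prod_{j=1}^n e^{-nQ(z_j)}\omega(z_j)\,dA(z_j).$$
For $\omega=1$, the normalized integrand is the law $\mathbb P$ of the eigenvalues of a random normal matrix. It is a determinantal process, and $Q(z)=|z|^2$ gives the complex Ginibre ensemble.

Root-type singularities of $\omega$ encode moments of random polynomials. Byun and Charlier [11] and Noda [22] placed the singularity on a circle and obtained the moments of $\prod_j(|z_j|-\rho)$ for radial $Q$. Singularities at points [10, 29] give the moments of the characteristic polynomial
$$p_n(z):=\prod_{j=1}^n(z-z_j).$$
A central motivation for such Fisher–Hartwig asymptotics is to understand how large $|p_n|$ can be. However, moments describe the typical size of the measure $|p_n|^\gamma$ only for $\gamma$ below the critical value
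$$\gamma_c:=2\sqrt2 .$$
*In this paper we determine the limit law of this measure for all $\gamma\geq\gamma_c$, and the limit law of the maximum of $|p_n|$.*

Let $\sigma=\Delta Q\,\mathbf 1_S\,dA$ be the equilibrium measure and $S$ the droplet. Let $\check Q(z)=2\int\log|z-w|\,d\sigma(w)+\mathrm{const}$, with the constant chosen so that $\check Q=Q$ on $S$.

**Assumptions 1.1.**

1. $Q\in C^2(\mathbb C)$ and $\liminf_{|z|\to\infty}Q(z)/\log|z|^2>1$.
2. $Q$ is real-analytic with $\Delta Q>0$ near $S$, and $Q>\check Q$ outside $S$.
3. $\partial S$ is a real-analytic Jordan curve.

No symmetry is assumed. Write $D:=\operatorname{int}S$ and
$$\Psi_n(z):=\log|p_n(z)|-n\int\log|z-w|\,d\sigma(w),\qquad m_n:=\frac1{\sqrt2}\Big(\log n-\frac34\log\log n\Big).$$
By [3, 28], $\Psi_n$ converges on $D$, as a random distribution, to $\mathfrak m+\mathsf G/\sqrt2$. Here $\mathsf G$ is a centered Gaussian field, and
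$$\mathbb E\,\mathsf G(z)\mathsf G(w)=\log\frac{\operatorname{cap}S}{|z-w|},\qquad \mathfrak m(z):=\frac14\Big(1+\log\Delta Q(z)-\int_{\partial S}\log\Delta Q\,d\varpi\Big),\tag{1.1}$$
where $\operatorname{cap}$ is logarithmic capacity and $\varpi$ is harmonic measure from infinity. The critical chaos of $\mathsf G$ is
$$\mathcal M:=\lim_{\varepsilon\to0}\sqrt{\log(1/\varepsilon)}\;e^{2\mathsf G_\varepsilon-2\mathbb E\mathsf G_\varepsilon^2}\,d^2z,$$
where $\mathsf G_\varepsilon$ is a mollification at scale $\varepsilon$. Our results are expressed through the random measure
$$d\mathcal Z:=(\operatorname{cap}S)^2\,(\Delta Q)^2\,e^{\gamma_c\mathfrak m}\,d\mathcal M .$$

**Theorem 1.2 (law of the maximum).** *There is a universal constant $C_*\in(0,\infty)$ with the following property. Let $Q$ satisfy Assumptions 1.1, and let $K\subset D$ be compact, with nonempty interior and boundary of zero area. Then, for every continuous $h\colon K\to\mathbb R$,*
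$$\lim_{n\to\infty}\mathbb P\big(\Psi_n\le m_n+h\text{ on }K\big)=\mathbb E\exp\Big(-C_*\int_Ke^{-\gamma_ch}\,d\mathcal Z\Big).$$
*In particular, if $\mathcal G$ is a standard Gumbel variable independent of $\mathcal Z$, then*
$$\max_K\Psi_n-\frac{\log n}{\sqrt2}+\frac{3\log\log n}{4\sqrt2}\ \longrightarrow\ \frac{\mathcal G+\log\big(C_*\mathcal Z(K)\big)}{2\sqrt2}\qquad\text{in law}.$$

For a Ginibre matrix $G_n$ with entries of variance $1/n$, we have $\Psi_n(z)=\log|\det(z-G_n)|-\frac n2(|z|^2-1)$ on the unit disk, and $\mathcal Z$ is a constant multiple of $\mathcal M$.

Theorem 1.2 is the case "$\gamma=\infty$" of our second result. Define random measures on $D$ by
$$d\nu_{n,\gamma}:=a_{n,\gamma}\,e^{\gamma\Psi_n}\,d\sigma,\qquad a_{n,\gamma}:=\begin{cases}ne^{-\gamma m_n},&\gamma>\gamma_c,\\ n^{-1}\sqrt{\log n},&\gamma=\gamma_c.\end{cases}$$

**Theorem 1.3 (critical chaos and freezing).** *For every $\gamma\ge\gamma_c$ there is a universal constant $C(\gamma)\in(0,\infty)$ such that, under Assumptions 1.1,*
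$$\lim_{n\to\infty}\mathbb E\,e^{-\nu_{n,\gamma}(g)}=\mathbb E\exp\Big(-C(\gamma)\int g^{\gamma_c/\gamma}\,d\mathcal Z\Big),\qquad 0\le g\in C_c(D).\tag{1.2}$$
*Thus $\nu_{n,\gamma_c}\to C(\gamma_c)\mathcal Z$ in law for the vague topology. For $\gamma>\gamma_c$, the limit of $\nu_{n,\gamma}$ is purely atomic: given $\mathcal Z$, it is a stable random measure of index $\gamma_c/\gamma$.*

**Remark 1.4.** Since $K$ may be disconnected, Theorem 1.2 also gives the joint law of the maxima over disjoint regions. The factor $(\Delta Q)^2$ in $\mathcal Z$ accounts for the local density: replacing $n$ by $n\Delta Q(z)$ multiplies $e^{\gamma_cm_n}$ by $\Delta Q(z)^2+o(1)$.

**Remark 1.5.** The constants are obtained as limits, and we have no closed formula for them. We do not treat sets $K$ that touch $\partial S$, nor inverse temperatures other than $\beta=2$.

### Related works

Fyodorov, Hiary and Keating [16] predicted the law of the maximum, and the freezing transition, for random unitary matrices. For the maximum in the circular ensembles, the first term was proved in [4], the second in [23], tightness in [12], and convergence in law in [24].

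In the plane, Lambert [18] proved that $\max_K\Psi_n/\log n\to1/\sqrt2$ for the Ginibre ensemble; see [18, 19] for the conjectured refinement. This law of large numbers was extended to all temperatures in [19], to general potentials in [25], and to matrices with independent entries in [13]. Bourgade, Dubach, Hartung and Keles [10] obtained the joint moments of $|p_n|$ for general potentials, and convergence to multiplicative chaos for $\gamma<\gamma_c$. To our knowledge, Theorems 1.2 and 1.3 are new even for the Ginibre ensemble.

Several of our tools have a history. Ward identities for this model were developed in [3], and their quadratic remainder is the angle, or anisotropy, term of [5, 21]. Reading such an identity as an approximate Gaussian integration by parts is in the spirit of Stein's method [20]. The interpolation follows Kahane [17]. The strategy of comparing a non-Gaussian field with the free field scale by scale, in order to study its maximum, was used for the sine-Gordon model in [6], by different means. Everything we need about Gaussian extremes comes from Biskup and Louidor [8, 9] and Ding and Zeitouni [14].

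### Outline

Section 2 shows that all scales between $\ell/\sqrt n$ and a fixed macroscopic scale may be replaced by an independent Gaussian field, at a cost $O(\ell^{-1/4})$ uniformly in $n$ (Proposition 2.5). The replacement runs from coarse scales to fine scales, and this order is the key point. At scale $r/\sqrt n$, the error in the Ward identity is $O(r^{-1/2})$ in every $L^p$, but it must be evaluated at a high point of the field. Since the coarser scales are already independent of the particles, the choice of that point biases the particles only by a power of $r$. Hölder's inequality absorbs this bias. No barrier estimate for $\Psi_n$ is needed.

Section 3 treats the remaining microscopic scales as an independent decoration of a Gaussian field, and then proves both theorems. The quoted results, (A1)–(A5), are stated in Appendix A.

## 2 Global analysis: replacement by a Gaussian field

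Fix a compact set $K_0\subset D$ and $0<\delta<\operatorname{dist}(K_0,\partial S)/40$. Throughout this section we magnify the plane by $\sqrt n$, and still write $z_j$ for the particles. Put
$$V(z):=nQ(z/\sqrt n),\quad \varrho:=\Delta V,\quad \mu:=\varrho\,\mathbf 1_{\sqrt nS}\,dA,\quad \mathcal K:=\sqrt nK_0,\quad R:=\delta\sqrt n,$$
and let $\mathcal U$ be the $20R$-neighborhood of $\mathcal K$. On $\mathcal U$ we have $\varrho\ge\varrho_0:=\min_S\Delta Q$ and $|\nabla^j\varrho|\le C_jR^{-j}$. Set
$$\Lambda:=\sum_j\delta_{z_j}-\mu,\qquad X(y):=\sqrt2\,\Lambda(\log|y-\cdot|)=\sqrt2\,\Psi_n(y/\sqrt n).$$
We write $\xi^\circ:=\xi-\mathbb E\xi$, and $\|\cdot\|_p$ for the norm of $L^p(\mathbb P)$. We assume that $n$ is large. Constants never depend on $n$, on the scales $r,s,\ell$, or on points of $\mathcal K$.

### 2.1 Linear statistics

For $1\le s\le R$, a *bump of size $s$* is a function supported in a disk of radius at most $10s$ inside $\mathcal U$, with $|\nabla^jg|\le C_js^{-j}$ for all $j\geq 0$. A *symbol* is a function on $\mathbb C$ with $|\nabla^jg|\le C_jR^{-j}$ for all $j\geq0$.

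**Lemma 2.1.** *Let $g$ be real-valued.*

*(a) If $g$ is Lipschitz and supported in $\mathcal U$, then $\operatorname{Var}\Lambda(g)\le C\int|\nabla g|^2$. If moreover $g\in C^2$ and $|\Delta g|\le\varrho_0/2$, then $\log\mathbb Ee^{\Lambda^\circ(g)}\le C\int|\nabla g|^2$.*

*(b) If $g$ is bounded and Lipschitz, then $\log\mathbb Ee^{\Lambda^\circ(g)}\le Cn\,e^{2\sup|g|}\operatorname{Lip}(g)^2$.*

*(c) If $g$ is a bump or a symbol, then $\|\Lambda(g)\|_p=O(1)$ for every $p<\infty$. The bound involves only finitely many of the $C_j$.*

*Proof.* The second derivative of $t\mapsto\log\mathbb Ee^{t\Lambda^\circ(g)}$ is the variance of $\Lambda(g)$ in the ensemble with potential $V-tg$. Let $t\in[0,1]$. Let $P_t$ be the projection of $L^2(e^{-V+tg})$ onto the polynomials of degree less than $n$. Let $\pi_j$ be the orthonormal polynomials and $\mathbf K_t$ the correlation kernel. The variance equals
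$$\sum_{j<n}\|(1-P_t)g\pi_j\|^2=\frac12\iint|g(z)-g(w)|^2|\mathbf K_t(z,w)|^2\,dA\,dA.\tag{2.1}$$

(a) The function $\phi=n\check Q(\cdot/\sqrt n)-tg$ is subharmonic, and $\Delta\phi\ge\varrho_0/2$ on $\mathcal U$. For $t=0$ this needs no condition on $\Delta g$. Hörmander's estimate gives a solution of $\bar\partial u=\pi_j\bar\partial g$ with
$$\int|u|^2e^{-\phi}\le\frac2{\varrho_0}\int|\pi_j\bar\partial g|^2e^{-\phi}.$$
As $\phi=2n\log|z|+O(1)$ at infinity, the entire function $g\pi_j-u$ is a polynomial of degree less than $n$. Also $\phi\le V-tg$, with equality on $\mathcal U$. Hence (2.1) is at most $C\int|\nabla g|^2\mathbf K_t(z,z)\,dA$. Finally, $\mathbf K_t(z,z)\le C$ on $\mathcal U$ by the sub-mean value inequality, because $\Delta(V-tg)$ is bounded near $\mathcal U$.

(b) The right side of (2.1) is at most $\operatorname{Lip}(g)^2$ times its value for the function $z$. For that function only the term $j=n-1$ on the left survives, and it is at most $\|z\pi_{n-1}\|^2$. The extremal property of reproducing kernels gives $\mathbf K_t(z,z)\le e^{2\sup|g|}\mathbf K_0(z,z)$. By the exterior bound in (A1), $\|z\pi_{n-1}\|^2\le Cne^{2\sup|g|}$.

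(c) Apply (a) or (b) to $\pm cg$ with $c$ small to bound $\Lambda^\circ(g)$. For a bump, $\mathbb E\Lambda(g)=O(s^2/n)$ by (A1). For a symbol, $\mathbb E\Lambda(g)=O(1)$ by (A2) and the Banach–Steinhaus theorem. The part of $g$ outside a disk of radius $C\sqrt n$ is negligible by (A1). ∎

We also need a bilinear form of (c). Suppose that $a(y,w)$ is a bump in $y$, and a bump (possibly of another size) or a symbol in $w$. We mean that the supporting disks are fixed and that the corresponding bounds hold for all mixed derivatives. Then
$$\Big\|\iint a\,d\Lambda\,d\Lambda\Big\|_p=O(1).\tag{2.2}$$
Indeed, a Fourier expansion in $y$ gives $a=\sum_{m\in\mathbb Z^2}e_m(y)a_m(w)$. The $e_m$ are bumps whose constants grow polynomially in $m$, and the constants of $a_m$ decay faster than any power. Now apply (c) and the Cauchy–Schwarz inequality.

We next fix a decomposition into scales. Let $\psi\in C_c^\infty(\{|z|<1/2\})$ be radial and nonincreasing with $\int\psi^2\,d^2z=1$, and let $k:=\psi*\psi$. Then $k$ is radial, nonincreasing and supported in the unit disk, with $k(0)=1$ and $\hat k\ge0$. Put
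$$k_r:=k(\cdot/r),\qquad u_r:=-\int_0^rk_s\,\frac{ds}s,\qquad \eta(z):=-\frac{k'(|z|)}{2\pi|z|},\qquad\eta_r:=r^{-2}\eta(\cdot/r).$$
The function $\eta$ is a smooth probability density. Comparing radial derivatives, we find
$$u_r=\log|\cdot|-\eta_r*\log|\cdot|,\qquad -\log_+(r/|z|)\le u_r(z)\le0 .$$
Consequently $\chi_r:=\hat\eta_r$ satisfies
$$r\partial_r\chi_r(\zeta)=-\frac{|\zeta|^2}{2\pi}\,\widehat{k_r}(\zeta)\le0,\qquad 0\le\chi_r\le1.\tag{2.3}$$
Fix $z_0\in\mathcal K$, and define
$$Y_r:=X^\circ-\eta_r*X^\circ,\qquad B:=\eta_R*X^\circ,\qquad\Xi_r:=Y_r+B-B(z_0).$$
The fine field $Y_r(z)=\sqrt2\Lambda^\circ(u_r(z-\cdot))$ depends only on the particles within distance $r$ of $z$.

**Lemma 2.2.** *For every $t\ge-1/3$, we have $\mathbb Ee^{t\Xi_r(z)}\le(2r)^{C(t)}$ for $z\in\mathcal K$ and $1\le r\le R$.*

*Proof.* Let $r_0=\min(r,r_1)$, where $r_1=r_1(t)$ is a large constant. By Hölder's inequality, it suffices to bound the exponential moments of order $3t$ of the three variables $Y_{r_0}(z)$, $Y_r(z)-Y_{r_0}(z)$ and $B(z)-B(z_0)$.

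Since $u_{r_0}\le0$, the first variable is bounded above by a constant. For $t<0$, use the inequality $\mathbb E\prod_j(1+f(z_j))\le\exp\int f\,\mathbf K_0(w,w)\,dA$ for $f\ge0$, which follows from Hadamard's inequality. We apply it to $f=e^{3\sqrt2tu_{r_0}(z-\cdot)}-1$, which is integrable because $3\sqrt2|t|<2$.

For the second variable, $|\Delta(u_r-u_{r_0})|\le Cr_1^{-2}$ and $\int|\nabla(u_r-u_{r_0})|^2\le C\log 2r$. So Lemma 2.1(a) applies once $r_1$ is large. The third variable is covered by Lemma 2.1(b). ∎

### 2.2 The Ward identity

Let $1\le r\le R$, and let $T_r$ be convolution with $\eta_r-\eta_R$. For $z\in\mathcal K$ put
$$f_z:=k_r(\cdot-z),\qquad v_z:=-\frac{\bar\partial f_z}{\sqrt2\,\varrho},\qquad\mathcal D_z:=\sum_jv_z(z_j)\cdot\nabla_{z_j},$$
where complex numbers are identified with vectors. Then $rv_z$ is a bump of size $r$, and $v_z(z)=0$.

The next lemma says that moving the particles along $v_z$ shifts the field by $f_z$, as a Cameron–Martin shift would.

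**Lemma 2.3.** *There are functions $\mathcal A_z$ and $\mathcal E_z(y)$ of the particles, with*
$$\|\mathcal A_z\|_p+\|\mathcal E_z(y)\|_p\le C_p\,r^{-1/2}\qquad(z,y\in\mathcal K,\ p<\infty),$$
*such that*
$$\mathcal D_z(X-T_rX^\circ)(y)=(1-T_r)f_z(y)-v_z(y)\cdot\nabla X(y)+\mathcal E_z(y),\tag{2.4}$$
*and, for every $C^1$ function $\Phi$ of the particles with $\Phi$ and $\mathcal D_z\Phi$ bounded,*
$$\mathbb E\big[\mathcal D_z\Phi\big]=\mathbb E\big[\big(-\sqrt2\Lambda^\circ(f_z)+\mathcal A_z\big)\Phi\big].\tag{2.5}$$

*Proof.* We drop the index $z$. Let
$$a(y,w):=\frac{v(y)-v(w)}{y-w},\qquad a(y,y):=0.$$
By the Cauchy–Pompeiu formula, $\int v(w)(y-w)^{-1}d\mu(w)=-f(y)/\sqrt2$ for all $y\in\mathbb C$. On the droplet, $\partial V(y)=\int(y-w)^{-1}d\mu(w)$. Therefore
$$\int a(y,w)\,d\mu(w)=v(y)\partial V(y)+f(y)/\sqrt2.\tag{2.6}$$

Integration by parts gives $\mathbb E[\mathcal D\Phi]=\mathbb E[\mathcal S\Phi]$, where
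$$\mathcal S=-\sum_j\operatorname{div}v(z_j)-\operatorname{Re}\sum_{j,k}a(z_j,z_k)+2\operatorname{Re}\sum_jv(z_j)\partial V(z_j).$$
In particular $\mathbb E\mathcal S=0$. Insert $\sum\delta_{z_j}=\mu+\Lambda$ and use (2.6). The terms with $\partial V$ cancel up to a constant, and we obtain (2.5) with
$$\mathcal A=-\Big(\Lambda(\operatorname{div}v)+\operatorname{Re}\iint a\,d\Lambda\,d\Lambda\Big)^\circ .$$

Next,
$$\mathcal DX(y)=-\sqrt2\operatorname{Re}\sum_j\frac{v(z_j)}{y-z_j}=f(y)-\sqrt2\operatorname{Re}\Lambda\Big(\frac{v}{y-\cdot}\Big),$$
while $v(y)\cdot\nabla X(y)=\sqrt2\operatorname{Re}\Lambda\big(v(y)/(y-\cdot)\big)$. This gives (2.4) with
$$\mathcal E(y)=\sqrt2\operatorname{Re}\Lambda\big(a(y,\cdot)\big)+\sqrt2\operatorname{Re}\Lambda\big(v\,c(y-\cdot)\big),$$
where $c$ is $T_r$ applied to the function $1/w$. The last test function is $r^{-2}$ times a bump of size $r$, so it contributes $O(r^{-2})$ in $L^p$.

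It remains to estimate the terms containing $a$, and the divergence term. Let $\theta$ be a smooth radial cutoff, equal to $1$ on $\{|y|\le1\}$ and to $0$ on $\{|y|\ge2\}$. Put $s_0=r^{1/4}$, let $s$ run over the numbers $2^is_0<R$ with $i\geq0$, and let $s_*\in[R,2R)$ be the next such number. With $\theta_s=\theta((y-w)/s)$, write
$$a=a\theta_{s_0}+\sum_sa\,(\theta_{2s}-\theta_s)+a\,(1-\theta_{s_*}).$$

*Pieces with $s\le r$.* Such a piece has derivatives of order $j$ bounded by $C_jr^{-2}s^{-j}$. By a partition of unity, it is $r^{-2}$ times a sum of $O(r^2/s^2)$ kernels as in (2.2). It contributes $O(s^{-2})$ to $\|\mathcal A\|_p$, and $O(r^{-2})$ to $\|\mathcal E(y)\|_p$.

*Pieces with $s>r$, and the last piece.* Separate the terms $v(y)$ and $v(w)$. Each is $(rs)^{-1}$ times a kernel as in (2.2), up to exchanging the variables, with $s=s_*$ for the last piece. It contributes $O((rs)^{-1})$ to both norms.

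Summing over $s$, these two groups contribute $O(r^{-1/2})$.

*The short-range piece $a_0=a\theta_{s_0}$.* We have $|a_0|\le Cr^{-2}$. The number of particles within distance $2s_0$ of $y$ is $O(s_0^2)$ in $L^p$. Hence this piece contributes $O(r^{-3/2})$ to $\|\mathcal E(y)\|_p$.

Its contribution to $\mathcal A$, together with the divergence term, is the centered version of a statistic
$$-\operatorname{Re}\sum_{j\ne k}a_0(z_j,z_k)+\sum_ja_1(z_j),\qquad|a_1|\le Cr^{-2}s_0^2,$$
in which all variables lie in a disk of radius $3r$ inside $\mathcal U$. Expand its $m$-th cumulant in truncated correlation functions, which are sums of cyclic products of $\mathbf K_0$. The result is a finite sum of integrals indexed by *connected* graphs with at most $2m$ vertices. Each integrand contains $m$ factors $\operatorname{Re}a_0$ or $a_1$, and otherwise only factors $\mathbf K_0$.

Integrate along a spanning tree. By (A1), $\mathbf K_0$ is bounded on $\mathcal U^2$ and has bounded integral in each variable there, so each such factor costs $O(1)$. Each factor $a_0$ or $a_1$ costs $O(r^{-2}s_0^2)$, and the root costs $O(r^2)$. For $m\ge2$, the cumulant is therefore
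$$O\big(r^2(r^{-2}s_0^2)^m\big)=O(r^{-m/2}).$$
So the centered statistic is $O(r^{-1/2})$ in every $L^p$. ∎

### 2.3 Interpolation across scales

Fix $b\ge2$. Let $g=g_0^M$, where $g_0\ge0$ is smooth, nonzero and supported in $K_0$. The integer $M$ will be chosen large, independently of $g_0$. Let $\varphi\in C^2(\mathbb R)$ be bounded together with its first two derivatives. For a field $H$, put
$$q(z):=\varrho(z)g(z/\sqrt n),\qquad Z(H):=\int e^{bH}q\,dA,\qquad F(H):=\varphi(\log Z(H)).$$
The bracket $\langle\cdot\rangle$ denotes the average over independent points $z,y$, each with law $e^{bH}q\,dA/Z(H)$. We abbreviate $\varphi'=\varphi'(\log Z(H))$, and likewise for $\varphi''$.

Suppose that $H$ contains an independent centered Gaussian summand whose covariance $c(z,y)$ varies at rate $\dot c$. By Gaussian integration by parts, $\mathbb EF(H)$ then varies at rate
$$\frac{b^2}2\,\mathbb E\big[\varphi'\langle\dot c(z,z)\rangle+(\varphi''-\varphi')\langle\dot c(z,y)\rangle\big].\tag{2.7}$$
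In particular, if $\Gamma,\Gamma'$ are continuous centered Gaussian fields independent of $H$, then
$$|\mathbb EF(H+\Gamma)-\mathbb EF(H+\Gamma')|\le C\sup_{\mathcal K\times\mathcal K}|\operatorname{Cov}\Gamma-\operatorname{Cov}\Gamma'|.\tag{2.8}$$

The Fourier multiplier of $T_r$ is $\tau_r=\chi_r-\chi_R\in[0,1]$. Let $\Gamma_r$ be a smooth stationary centered Gaussian field, independent of the particles, whose covariance has Fourier transform
$$\big(1-(1-\tau_r)^2\big)\,\frac{2\pi}{|\zeta|^2}.\tag{2.9}$$
Define
$$H_r:=X-T_rX^\circ+\Gamma_r=\mathbb EX+Y_r+B+\Gamma_r .$$
Then $H_R=X$. If $X^\circ$ were a Gaussian free field, the law of $H_r$ would not depend on $r$. From now on the bracket refers to $H_r$.

**Lemma 2.4.** *Let $1\le r\le R$.*

*(a) Let $\xi(z,y)\ge0$ be a function of the particles with $\|\xi(z,y)\|_p\le C_pr^{-1/2}$ for all $p<\infty$ and $z,y\in\mathcal K$. Then $\mathbb E\langle\xi(z,z)\rangle+\mathbb E\langle\xi(z,y)\rangle\le Cr^{-1/4}$.*

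*(b) If $M$ is large enough, then $\mathbb E\langle|\nabla\log q|\rangle\le C$.*

*(c) $\mathbb E\langle|\nabla\Gamma_r|\rangle\le C/r$.*

*Proof.* Let $\pi$ be a deterministic probability measure, and let $\Xi$ and $\xi\ge0$ be random functions. For $p>1$,
$$\mathbb E\,\frac{\int\xi e^{b\Xi}d\pi}{\int e^{b\Xi}d\pi}\le\Big(\mathbb E\int\xi^pe^{b\Xi}d\pi\Big)^{1/p}\Big(\mathbb E\int e^{-b\Xi/(p-1)}d\pi\Big)^{(p-1)/p}.\tag{2.10}$$
To see this, first bound the ratio by $(\int\xi^pe^{b\Xi}d\pi)^{1/p}(\int e^{b\Xi}d\pi)^{-1/p}$ using Jensen's inequality. Then apply Hölder's inequality to $1=\int e^{b\Xi/p}e^{-b\Xi/p}d\pi$, and once more to the expectation.

(a) Condition on $\Gamma_r$. This does not change the law of the particles. Apply (2.10) with $\Xi=\Xi_r$ and $\pi$ proportional to $e^{b(\mathbb EX+\Gamma_r)}q\,dA$. By Cauchy–Schwarz and Lemma 2.2, the first factor is at most $C_{2p}r^{-1/2}(2r)^{C/p}$. For $p\geq 3b+1$, Jensen's inequality and Lemma 2.2 with $t=-1/3$ bound the second factor by $(2r)^{C/p}$. The constant $C$ in the exponents does not depend on $p$, so a large $p$ gives the bound for $\xi(z,z)$. For $\xi(z,y)$, use $\pi\otimes\pi$ and $\Xi_r(z)+\Xi_r(y)$ in the same way.

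(b) On $\{q>0\}$ we have $|\nabla\log q|\le Cn^{-1/2}/g_0(\cdot/\sqrt n)$. Apply (2.10) with $\pi$ proportional to $q\,dA$, $\Xi=H_r-B(z_0)$, $\xi=1/g_0(\cdot/\sqrt n)$ and $p=M$. Then $\int\xi^Md\pi\le C$. Moreover $\operatorname{Var}\Gamma_r\le C\log n$, and $\mathbb EX$ is bounded on $\mathcal K$ by (A2). With Lemma 2.2, the right side of (2.10) is $O(n^{C/M})$, where $C$ depends neither on $M$ nor on $g_0$. Take $M\ge2C$.

(c) Let $\xi$ be a first partial derivative of $\Gamma_r$. Since (2.9) is at most $4\pi\chi_r/|\zeta|^2$, we have $\operatorname{Var}\xi(z)\le Cr^{-2}$ and $|\operatorname{Cov}(\xi(z),\Gamma_r(y))|\le Cr^{-1}$. Gaussian integration by parts gives
$$\mathbb E\langle\xi^2\rangle\le Cr^{-2}+Cr^{-1}\mathbb E\langle|\xi|\rangle,$$
and the claim follows. ∎

**Proposition 2.5 (Gaussian replacement).** *For $1\le\ell\le R$,*
$$|\mathbb EF(X)-\mathbb EF(H_\ell)|\le C\ell^{-1/4}.$$
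*The constant depends on $\varphi$ only through $\sup|\varphi'|$ and $\sup|\varphi''|$.*

*Proof.* We differentiate in $r$. Since $r\partial_r(\eta_r*\log|\cdot|)=k_r$,
$$r\partial_r(X-T_rX^\circ)(z)=-\sqrt2\Lambda^\circ(f_z).$$
By (2.3) and (2.9), $r\partial_r\operatorname{Cov}(\Gamma_r(z),\Gamma_r(y))=-2(1-T_r)f_z(y)$. Hence (2.7) gives
$$r\partial_r\mathbb EF(H_r)=b\,\mathbb E\big[\varphi'\langle-\sqrt2\Lambda^\circ(f_z)\rangle\big]-b^2\,\mathbb E\big[\varphi'\langle(1-T_r)f_z(z)\rangle+(\varphi''-\varphi')\langle(1-T_r)f_z(y)\rangle\big].$$

For fixed $z$ and $\Gamma_r$, apply (2.5) to $\Phi_z=\varphi'\,e^{bH_r(z)}/Z(H_r)$. This is a $C^1$ function of the particles, since $e^{bX}$ contains the modulus of their characteristic polynomial to the power $\sqrt2b>1$. By equivalence of norms on polynomials of degree at most $n$, both $\Phi_z$ and $\mathcal D_z\Phi_z$ are bounded by $C_n\exp(2b\sup_{\mathcal K}|\Gamma_r|)$ times a factor of the same form. So we may also integrate over $z$ and $\Gamma_r$. We have
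$$\mathcal D_z\Phi_z=\frac{b\,e^{bH_r(z)}}{Z(H_r)}\Big(\varphi'\,\mathcal D_zH_r(z)+(\varphi''-\varphi')\langle\mathcal D_zH_r(y)\rangle_y\Big).$$
Insert (2.4). The terms $(1-T_r)f_z$ cancel exactly. Since $v_z(z)=0$, what remains is
$$r\partial_r\mathbb EF(H_r)=\mathbb E\Big[\varphi'\big\langle b^2\mathcal E_z(z)-b\mathcal A_z\big\rangle+b^2(\varphi''-\varphi')\big\langle\mathcal E_z(y)-v_z(y)\cdot\nabla X(y)\big\rangle\Big].$$

The terms with $\mathcal A$ and $\mathcal E$ are $O(r^{-1/4})$ by Lemmas 2.3 and 2.4(a). In the last term, write $X=H_r+T_rX^\circ-\Gamma_r$ and integrate by parts in $y$:
$$\langle v_z\cdot\nabla X\rangle_y=-\frac1b\langle\operatorname{div}v_z+v_z\cdot\nabla\log q\rangle_y+\langle v_z\cdot\nabla(T_rX^\circ-\Gamma_r)\rangle_y .$$
Here $|v_z|\le C/r$ and $|\operatorname{div}v_z|\le C/r^2$. Also
$$\nabla T_rX^\circ(y)=-\sqrt2\int_r^R\Lambda^\circ\big((\nabla k_s)(y-\cdot)\big)\frac{ds}s$$
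is $O(1/r)$ in every $L^p$, by Lemma 2.1(c). By the three parts of Lemma 2.4, the last term is therefore $O(1/r)$.

Thus $|r\partial_r\mathbb EF(H_r)|\le Cr^{-1/4}$. Integrating from $\ell$ to $R$ finishes the proof. ∎

## 3 Local analysis and proofs of the theorems

We return to the original units, and keep the same letters for the fields. Fix $\gamma\ge\gamma_c$ and $\ell\geq1$, and put
$$b:=\gamma/\sqrt2,\qquad\alpha:=2/b=\gamma_c/\gamma,\qquad\varepsilon:=\ell/\sqrt n.$$
Now $B=\eta_\delta*X^\circ$, and $Y:=Y_\ell$ is given by $Y(z)=\sqrt2\Lambda^\circ(u_\varepsilon(z-\cdot))$. On $K_0$ we have $Y\le C\ell^2$ and $\mathbb E|Y|\le C\ell^2$.

The field $B$ converges in law in $C(K_0)$ to $\eta_\delta*\mathsf G$. Indeed, its finite-dimensional distributions converge by (A2), and Lemma 2.1(c) bounds all moments of $\nabla B$, which gives tightness. From now on $\mathsf G$ is taken independent of the particles and of $\Gamma_\ell$.

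### 3.1 Decoupling the macroscopic field

**Lemma 3.1.** *Let $\pi_n$ be deterministic probability measures on $K_0$, and let $\lambda_n=e^{bY}\pi_n$. In every subsequential limit in law of the pair $(B,\lambda_n)$, the two components are independent.*

*Proof.* It suffices to show that $\Lambda^\circ(g_1)$ and $\lambda_n(g_2)$ are asymptotically independent, where $g_2\in C(K_0)$ and $g_1$ is a linear combination of functions $\eta_\delta*\log|x-\cdot|$.

Fix $\kappa>0$, and tile the plane with squares of side $n^{-1/4}$. Call a square *heavy* if its $\pi_n$-mass exceeds $\kappa$. The field $e^{bY}$ is bounded. By (A1) and (A3), its values in non-adjacent squares have covariance $o(1)$, uniformly. The contribution of the light squares to $\lambda_n(g_2)$ thus has variance $O(\kappa)+o(1)$.

There are at most $1/\kappa$ heavy squares. Using logarithmic cutoffs, choose a Lipschitz function $0\leq\theta_n\leq1$ with the following properties. It equals $1$ within distance $3n^{-1/4}$ of their centers, it vanishes at distance more than $n^{-1/8}$ from all of them, and $\int|\nabla\theta_n|^2\le C/(\kappa\log n)$. By Lemma 2.1(a), which is scale invariant, $\operatorname{Var}\Lambda(\theta_ng_1)\to0$.

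The variable $\Lambda^\circ((1-\theta_n)g_1)$ and the contribution of the heavy squares depend on the particles in two sets at distance at least $n^{-1/4}$. They are asymptotically independent by (A1) and (A3). Now let $\kappa\to0$. ∎

Let $\Theta$ be a stationary centered Gaussian field with covariance $-2\eta_\varepsilon*u_\varepsilon$, independent of everything else. This covariance is supported in a disk of radius $2\varepsilon$. In the units of Section 2, its Fourier transform is $2\chi_\ell(1-\chi_\ell)\,2\pi/|\zeta|^2\ge0$. With $g=g_0^M$ as before, put
$$W_n:=e^{b(Y+\Theta)},\qquad I_n:=a_{n,\gamma}\int g\,e^{\gamma\mathfrak m}\,e^{b\,\eta_\varepsilon*\mathsf G}\,W_n\,d\sigma .$$

**Lemma 3.2.** *With $C$ independent of $\ell$ and of $t>0$,*
$$\limsup_{n\to\infty}\big|\mathbb Ee^{-t\nu_{n,\gamma}(g)}-\mathbb Ee^{-tI_n}\big|\le C\ell^{-1/4}.$$

*Proof.* We have $e^{-t\nu_{n,\gamma}(g)}=F(X)$, where $\varphi$ is a translate of $x\mapsto\exp(-e^x)$. By Proposition 2.5 we may replace $X$ by $\mathbb EX+Y+B+\Gamma_\ell$. We then make three further replacements, each at cost $o(1)$.

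First, replace $\mathbb EX$ by $\sqrt2\,\mathfrak m$, using (A2).

Second, replace $B$ by $\eta_\delta*\mathsf G$. To do so, condition on $\Gamma_\ell$ and let $\pi_n$ be proportional to $g\,e^{\gamma\mathfrak m+b\Gamma_\ell}\,d\sigma$. For any deterministic sequence $\pi_n$, the variables
$$\log\lambda_n(e^{bB})\qquad\text{and}\qquad\log\lambda_n(e^{b\,\eta_\delta*\mathsf G})$$
are tight; for the lower bound use $\log\lambda_n(1)\ge b\int Yd\pi_n$. By Lemma 3.1 they have the same limit along any subsequence on which $(B,\lambda_n)$ converges in law. Hence their bounded-Lipschitz distance tends to zero, uniformly in $\pi_n$.

Third, replace $\eta_\delta*\mathsf G+\Gamma_\ell$ by $\eta_\varepsilon*\mathsf G+\Theta$. In the units of Section 2,
$$\chi_R^2+1-(1-\tau_\ell)^2=\chi_\ell^2+2\chi_\ell(1-\chi_\ell)-2\chi_R(1-\chi_\ell).$$
So the two covariances differ by at most $C\int\chi_R(1-\chi_\ell)|\zeta|^{-2}d^2\zeta=O(\ell^2/R^2)$, and (2.8) applies. ∎

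### 3.2 A Gaussian field with an independent decoration

We first describe the local limit of $W_n$. For $\lambda>0$, let $\{w_j\}$ be the Ginibre process of intensity $\lambda^2dA$. Let $\Theta_1$ be an independent centered Gaussian field with covariance $-2\eta*u_1$. Put
$$W^{\lambda}(y):=\exp\Big(b\Theta_1(y)+\sqrt2\,b\Big[\sum_ju_1(y-w_j)-\lambda^2\int u_1\,dA\Big]\Big).$$
The factor containing the points is a bounded continuous function of the configuration, since $e^{u_1}$ is continuous and at most $1$. By (A1), if $x_n\to x\in K_0$, then
$$W_n(x_n+\varepsilon\,\cdot)\longrightarrow W^{\lambda(x)}\quad\text{in law, locally uniformly},\qquad\lambda(x):=\ell\sqrt{\Delta Q(x)}.\tag{3.1}$$
By (A1) and (A3), the limits around finitely many points whose mutual distances are $\gg\varepsilon$ are independent. For fixed $\ell$, all positive moments of $W_n(z)$ are bounded.

**Lemma 3.3.** *There is a function $c_\gamma(\lambda,L)\in(0,\infty)$ of $\lambda>0$ and $L\geq1$, independent of $Q$ and $g$, such that*
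$$\limsup_{n\to\infty}\Big|\mathbb Ee^{-tI_n}-\mathbb E\exp\Big(-t^\alpha\int g^\alpha\,c_\gamma(\lambda(x),L)\,d\mathcal Z(x)\Big)\Big|\le\frac CL ,$$
*with $C$ independent of $\ell$, $L$ and $t>0$.*

The proof works for every $\ell>0$.

*Proof for $\gamma=\gamma_c$.* Here $b=2$, and $\operatorname{Var}(\eta_\varepsilon*\mathsf G)-\log(\operatorname{cap}S/\varepsilon)$ is a constant depending only on $\eta$. By (A4), the measures
$$d\mu_n:=a_{n,\gamma_c}\,e^{2\eta_\varepsilon*\mathsf G}\,dA$$
converge in probability to $c_\eta\ell^{-2}(\operatorname{cap}S)^2\mathcal M$, where $c_\eta>0$ depends only on $\eta$.

The covariance of $W_n(z)$ and $W_n(w)$ is bounded, and tends to zero uniformly for $|z-w|\ge\kappa$. Given $\mathsf G$, the variance of $I_n$ is therefore at most
$$C(\mu_n\otimes\mu_n)\{z,w\in K_0:|z-w|\le\kappa\}+o(1)\mu_n(K_0)^2.$$
As $\mathcal M$ has no atoms, this variance tends to zero in probability. By (3.1), $\mathbb EW_n(x)\to\mathbb EW^{\lambda(x)}(0)$ uniformly on $K_0$. Since $\ell^{-2}\Delta Q=\lambda^{-2}(\Delta Q)^2$, the claim holds, with no error term, for $c_{\gamma_c}(\lambda,L)=c_\eta\lambda^{-2}\,\mathbb EW^\lambda(0)$. ∎

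*Proof for $\gamma>\gamma_c$.* By the Markov property, $\mathsf G=\mathsf G_D+\mathfrak h$. Here $\mathsf G_D$ is the Dirichlet free field in $D$, and $\mathfrak h$ is an independent harmonic Gaussian field. Its variance is $\log(\operatorname{cap}S/r_D)$, where $r_D$ is the conformal radius. Hence
$$(\operatorname{cap}S)^2\mathcal M=e^{2\mathfrak h}\,r_D^2\,\mathcal M_D,\tag{3.2}$$
where $\mathcal M_D$ is the critical chaos of $\mathsf G_D$.

*Step 1: passage to the lattice.* Let $N=\lfloor L/\varepsilon\rfloor$, and let $\mathsf h$ be the discrete free field of (A5), independent of everything else. We regard functions on $\mathbb Z^2$ as constant on unit squares. Let $I_n'$ be $I_n$ with $\eta_\varepsilon*\mathsf G$ replaced by
$$z\mapsto(\eta_L*\mathsf h)(Nz)+\mathfrak h(z).$$
By (A5)(i), the covariances of these two fields differ by $O(1/L)+o(1)$ on $K_0\times K_0$. By (2.8), the replacement changes $\mathbb Ee^{-tI_n}$ by at most $C/L+o(1)$.

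With $\mathsf m_N=2\log N-\frac34\log\log N$, we have
$$\mathsf m_N=\sqrt2\,m_n+2\log(L/\ell)+\tfrac34\log2+o(1).$$
Substituting $y=Nz$, we obtain
$$I_n'=(1+o(1))\int A(y/N)\,e^{b(\eta_L*\mathsf h(y)-\mathsf m_N)}\,W_n(y/N)\,dA(y),$$
where
$$A:=2^{3b/4}\,(\lambda/L)^{2-2b}\,(\Delta Q)^b\,g\,e^{\gamma\mathfrak m+b\mathfrak h}.$$

*Step 2: low points are negligible.* Fix $b'\in(2,b)$ and $s>0$. Call $y$ *low* if $\mathsf h<\mathsf m_N-s$ at all sites within distance $L+2$ of $y$. By Jensen's inequality, $e^{b\,\eta_L*\mathsf h}\le\eta_L*e^{b\mathsf h}$. So, given $\mathsf h$ and $\mathfrak h$, the expected contribution of the low points is at most
$$C\sup|A|\;e^{-(b-b')s}\sum_xe^{b'(\mathsf h_x-\mathsf m_N)}.$$
By (A5)(ii), this tends to zero in probability as $s\to\infty$, uniformly in $n$. The same argument applied to the whole integral shows that $I_n'$ is tight.

*Step 3: the clusters.* Consider the local maxima in (A5)(iv) of height at least $\mathsf m_N-s$. Their number is tight, and their mutual distances tend to infinity.

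Outside the exceptional event in (A5)(iii), every site $x$ with $\mathsf h_x\ge\mathsf m_N-s$ lies within distance $r$ of one of these maxima. Indeed, the highest site within distance $r$ of $x$ is then a local maximum. So every point $y$ that is not low lies in one of the disks of radius $r+L+2$ around these maxima.

Restrict the integral to these disks. Since $W_n$ is independent of $\mathsf h$, we may condition on $\mathsf h$ and combine (A5)(iv) with (3.1). The restricted integral converges in law. Let $r\to\infty$ and then $s\to\infty$. Step 2 and monotone convergence give
$$I_n'\longrightarrow\sum_iA(x_i)\,e^{bs_i}J_i\quad\text{in law},\qquad J_i:=\int e^{-b\,\eta_L*\phi_i(y)}\,W_i^{\lambda(x_i)}(y/L)\,dA(y).$$
Here $(x_i,s_i,\phi_i)$ are the points of the Cox process in (A5)(iv), and the decorations $W_i$ are conditionally independent. Given $x_i$, the law of $J_i>0$ depends only on $\lambda(x_i)$, $L$ and $b$. Write $J_{\lambda,L}$ for a variable with this law.

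*Step 4: the Laplace transform.* For $a\ge0$,
$$\int_{\mathbb R}\big(1-\exp(-ae^{bs})\big)e^{-2s}\,ds=\tfrac12\Gamma(1-\alpha)\,a^\alpha .$$
We use the Laplace functional of a Poisson process, together with (3.2) and the identities $b\alpha=2$ and $\gamma\alpha=\gamma_c$. This gives the stated limit for $I'_n$, with
$$c_\gamma(\lambda,L)=\tfrac12c_0\,\Gamma(1-\alpha)\,2^{3/2}(\lambda/L)^{2\alpha-4}\,\mathbb EJ_{\lambda,L}^\alpha\in(0,\infty].$$
To see that this is finite, take $Q=|z|^2$ and $\ell=\lambda$. An infinite value would make the limit of $I_n'$ almost surely infinite, contrary to Step 2. ∎

### 3.3 Proof of Theorem 1.3

Lemmas 3.2 and 3.3 give, uniformly in $t>0$,
$$\limsup_{n\to\infty}\Big|\mathbb Ee^{-t\nu_{n,\gamma}(g)}-\mathbb E\exp\Big(-t^\alpha\int g^\alpha c_\gamma\big(\ell\sqrt{\Delta Q},L\big)\,d\mathcal Z\Big)\Big|\le C\big(\ell^{-1/4}+L^{-1}\big).\tag{3.3}$$

First take $Q=|z|^2$ and one fixed $g$. Since $0<\mathcal Z(g^\alpha)<\infty$ almost surely, $\Omega(c):=\mathbb Ee^{-c\mathcal Z(g^\alpha)}$ is a decreasing homeomorphism from $[0,\infty]$ onto $[0,1]$. The first term in (3.3) does not depend on $\ell$ or $L$. Therefore
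$$\sup_{t>0}\big|\Omega(t\,c_\gamma(\ell,L))-\Omega(t\,c_\gamma(\ell',L'))\big|\to0\qquad\text{as }\ell,\ell',L,L'\to\infty.$$
Taking $t=1$ shows that $c_\gamma(\ell,L)$ has a limit $C(\gamma)\in[0,\infty]$ as $\ell,L\to\infty$. For large fixed $\ell,L$, we then have
$$\sup_{t>0}\big|\Omega(t\,c_\gamma(\ell,L))-\Omega(t\,C(\gamma))\big|<1 .$$
Letting $t\to\infty$ excludes $C(\gamma)=0$, and letting $t\to0$ excludes $C(\gamma)=\infty$.

For general $Q$, it follows that $c_\gamma(\ell\sqrt{\Delta Q},L)\to C(\gamma)$ uniformly on $S$. So (3.3) proves (1.2) for $g=g_0^M$. Both sides of (1.2) are monotone in $g$, and $K_0$ is arbitrary. Approximation from above and below gives (1.2) for all $0\le g\in C_c(D)$. ∎

### 3.4 Proof of Theorem 1.2

Extend $h$ continuously to $D$, and let $K_n$ be the $n^{-1/2}$-neighborhood of $K$. For $\gamma\geq3$, put
$$M_n:=\max_K(\Psi_n-m_n-h),$$
$$S^-_{n,\gamma}:=\frac1\gamma\log\nu_{n,\gamma}(\mathbf 1_Ke^{-\gamma h}),\qquad S^+_{n,\gamma}:=\frac1\gamma\log\nu_{n,\gamma}(\mathbf 1_{K_n}e^{-\gamma h}).$$
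Let $\mathcal Z_h:=\int_Ke^{-\gamma_ch}d\mathcal Z$, which lies in $(0,\infty)$ almost surely. Since $\mathcal Z(\partial K)=0$ almost surely, approximation in (1.2) from above and below gives
$$\mathbb E\exp\big(-e^{\gamma(S^\pm_{n,\gamma}-x)}\big)\longrightarrow\mathbb E\exp\big(-C(\gamma)e^{-\gamma_cx}\mathcal Z_h\big),\qquad x\in\mathbb R.\tag{3.4}$$
In particular, $S^\pm_{n,\gamma}$ is tight for each $\gamma$.

We compare these variables with $M_n$. For a suitable constant $C_1$, the function $w\mapsto\Psi_n(w)+C_1n|w-z|^2$ is subharmonic, and hence so is its exponential. The sub-mean value inequality on the disk of radius $(\gamma n)^{-1/2}$ around the maximizer gives
$$M_n\le S^+_{n,\gamma}+\frac{\log(C\gamma)}\gamma+o(1).\tag{3.5}$$
In the other direction, we bound $\gamma-3$ of the $\gamma$ powers by the maximum:
$$S^-_{n,\gamma}\le\Big(1-\frac3\gamma\Big)M_n+\frac3\gamma S^-_{n,3}.\tag{3.6}$$
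With $\gamma=4$, these two inequalities show that $M_n$ is tight.

Choose a sequence $\gamma\to\infty$ along which $C(\gamma)$ tends to some $C_*\in[0,\infty]$. This choice does not involve $Q$, $K$ or $h$. The functions $\exp(-e^{\gamma y})$ tend to $\mathbf 1_{y<0}$, uniformly on $\{|y|\ge\kappa\}$ for each $\kappa>0$. So (3.4)–(3.6) imply, for every $x$ and every $\kappa>0$,
$$\mathbb E\exp\big(-C_*e^{-\gamma_c(x-\kappa)}\mathcal Z_h\big)\le\liminf_n\mathbb P(M_n\le x)\le\limsup_n\mathbb P(M_n\le x)\le\mathbb E\exp\big(-C_*e^{-\gamma_c(x+\kappa)}\mathcal Z_h\big).$$
Tightness of $M_n$ forces $0<C_*<\infty$. Letting $\kappa\to0$ and taking $x=0$ proves the first assertion. The second follows by taking $h$ constant. ∎

## Appendix A Results quoted from the literature

We state these results in the normalization of Section 1. Let $\mathbf K_n$ be the correlation kernel of $\mathbb P$ with respect to $dA$.

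**(A1) Kernel estimates** [1, 2, 3]. On $\mathbb C$, we have $\mathbf K_n(z,z)\le Cne^{-n(Q-\check Q)(z)}$. Uniformly for $z$ in a compact subset of $D$ and $w\in\mathbb C$,
$$\mathbf K_n(z,z)=n\Delta Q(z)+O(1),\qquad|\mathbf K_n(z,w)|\le Cn\,e^{-c\sqrt n\min(|z-w|,1)}\,e^{-n(Q-\check Q)(w)/2}.$$
If $x_n\to x\in D$, the process $\{\sqrt n(z_j-x_n)\}$ converges in law to the Ginibre process of intensity $\Delta Q(x)\,dA$.

**(A2) Macroscopic fluctuations** [3, 28]. Let $f^S$ be equal to $f$ on $S$, and to its bounded harmonic extension outside $S$. For real $f\in C_c^\infty(\mathbb C)$,
$$\mathbb E\sum_jf(z_j)-n\sigma(f)\to\frac12\int\big(\mathbf 1_S+(\log\Delta Q)^S\big)\Delta f\,dA,$$
and $(\sum_jf(z_j))^\circ$ converges in law to a centered Gaussian variable of variance $\frac14\int|\nabla f^S|^2dA$.

By (A1), test functions of logarithmic growth are also allowed, and this gives (1.1). We use one further consequence: $\mathbb E\Psi_n\to\mathfrak m$ locally uniformly in $D$. Indeed, this convergence holds in the sense of distributions, and $\Delta\mathbb E\Psi_n$ is locally bounded by (A1).

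**(A3) Mixing** [26]. Let $F_1,F_2$ be real functions, bounded by $1$, of the particles in disjoint Borel sets $E_1,E_2$. Then
$$|\operatorname{Cov}(F_1,F_2)|\le4\int_{E_1}\int_{E_2}|\mathbf K_n|^2\,dA\,dA.$$

**(A4) Critical chaos** [15, 27]. The limit defining $\mathcal M$ exists in probability and does not depend on the smooth mollifier. Almost surely, $\mathcal M$ is locally finite, has no atoms, and charges every nonempty open set. It almost surely gives no mass to a fixed set of zero area.

**(A5) The discrete Gaussian free field** [7, 8, 9, 14]. Let $\mathsf h$ be the discrete free field on $\{x\in\mathbb Z^2:\operatorname{dist}(x/N,D^c)>2/N\}$ with zero boundary values. It is normalized so that its variance in the bulk is $\log N+O(1)$. Put $\mathsf m_N=2\log N-\frac34\log\log N$.

(i) Let $G_D(z,w)\sim\log(1/|z-w|)$ be the Green function of $D$, and extend $\mathsf h$ as a constant on unit squares. Uniformly for $y/N$ and $y'/N$ in a compact subset of $D$,
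$$\mathbb E\,\mathsf h(y)\mathsf h(y')=G_D(y/N,y'/N)+O(|y-y'|^{-1})+o(1).$$

(ii) For $b>2$, the sums $\sum_xe^{b(\mathsf h_x-\mathsf m_N)}$ are tight.

(iii) For every $s$,
$$\lim_{r\to\infty}\limsup_{N\to\infty}\mathbb P\big(\exists x,y:\ \mathsf h_x,\mathsf h_y\ge\mathsf m_N-s,\ r<|x-y|<N/r\big)=0.$$

(iv) Call $x$ a local maximum if it maximizes $\mathsf h$ within distance $\sqrt N$ of $x$. As $x$ ranges over the local maxima, the triples
$$\big(x/N,\ \mathsf h_x-\mathsf m_N,\ \mathsf h_x-\mathsf h_{x+\cdot}\big)$$
form a point process. It converges vaguely in law to the Cox process with intensity
$$c_0\,r_D(x)^2\mathcal M_D(dx)\otimes e^{-2s}ds\otimes\upsilon(d\phi).$$
The constant $c_0>0$ and the probability measure $\upsilon$ on $[0,\infty)^{\mathbb Z^2}$ do not depend on $D$. The convergence is proved in [8], and the spatial measure is identified in [9].
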